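\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\df}{\partial}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title{Undecidability for Legendrian surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
No algorithm can decide whether the simply connected Stein surfaces
built from two Legendrian links in $\rr^3$ are symplectomorphic, or
whether such a surface contains a Lagrangian sphere. The obstruction
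comes from Legendrian contact homology: a module over the
Chekanov--Eliashberg DGA with the cohomology of a sphere lifts to
covering spaces, including some that the Stein surface itself does not
have.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Legendrian surgery}

A basic problem about Legendrian links is to understand the manifolds
that they build. Attaching Weinstein handles to the four-ball along a
Legendrian link $\Lambda$ in the standard contact $\rr^3$ produces a
simply connected Stein surface $X_\Lambda$ (Eliashberg
\cite{eliashberg}, Gompf \cite{gompf}). One would like to tell from two
diagrams whether the resulting surfaces are symplectomorphic, and from
one diagram which Lagrangians the surface contains. For the links
themselves, the comparison problem has been solved: Dynnikov and
Prasolov \cite{dp} gave an algorithm that decides Legendrian isotopy.

The main tool for studying the surfaces is \textit{Legendrian contact
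homology}, the homology of the Chekanov--Eliashberg differential graded
algebra (DGA) \cite{chv}. Sabloff's duality theorem \cite{sabloff} showed
that the linearizations of this DGA behave like the homology of a
manifold. The surgery formula of Bourgeois, Ekholm and Eliashberg
\cite{bee} later tied the DGA to the Floer theory of $X_\Lambda$.

Several neighboring problems are known to be unsolvable. Markov
\cite{markov} used the fundamental group to show that four-manifolds
cannot be compared algorithmically. Seidel \cite[Corollary 6.8]{seidel}
proved the same for simply connected Liouville domains of high
dimension, and McLean \cite{mclean} for Stein structures on Euclidean
spaces of high dimension. Manolescu and Rozenblyum \cite{mr} treated
abstract semifree DGAs. None of these arguments applies to $X_\Lambda$,
which has neither a fundamental group nor room for an $h$--principle.

This paper shows that both problems about $X_\Lambda$ are nevertheless
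unsolvable. Throughout, symplectomorphisms and closed Lagrangians are
taken in the completions of the Stein surfaces.

\begin{thm} \label{thm:main}
Let $G_0$ be a finitely presented group. There are a Legendrian link
$\Lambda_* \subset \rr^3$ and an algorithm that assigns to each word $v$
in the generators of $G_0$ a Legendrian knot
$K_v \subset \rr^3 \setminus \Lambda_*$, such that the Stein surfaces
$X_v = X_{\Lambda_* \cup K_v}$ have the following properties. Here $X_1$
is the surface assigned to the empty word.
\begin{enumerate}
\item If $v = 1$ in $G_0$, then $X_v$ is symplectomorphic to $X_1$, and
  it contains a Lagrangian sphere.
\item If $v \neq 1$ in $G_0$, then $X_v$ contains no Lagrangian sphere.
\item All of the $X_v$ are homeomorphic, and their boundaries are
  contactomorphic.
\end{enumerate}
\end{thm}

Taking $G_0$ to have unsolvable word problem \cite{boone} gives:

\begin{cor} \label{cor:main}
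There are simply connected Stein surfaces $X_1$ and $X'$ for which no
algorithm decides any one of the following questions.
\begin{enumerate}
\item Given a Legendrian link $\Lambda \subset \rr^3$, is $X_\Lambda$
  symplectomorphic to $X_1$?
\item Given a Legendrian link $\Lambda \subset \rr^3$, does $X_\Lambda$
  contain a Lagrangian sphere?
\item Given a Legendrian knot in $\df X'$, does it bound a Lagrangian
  disk in $X'$?
\end{enumerate}
\end{cor}

By part (3) of the theorem, the first two questions remain undecidable
for fillings of a single contact manifold that all have the same
homeomorphism type.

\subsection{Covering space motivation}

The construction starts from a Stein surface with a large fundamental
group. Take a surface bundle over a planar surface, and attach two
handles along curves in fibers over different boundary circles. If
parallel transport carries one curve to the other, then the two cores
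should join up into a Lagrangian sphere. The monodromy group can be
chosen to have an unsolvable membership problem, following Mihailova
\cite{mihailova}; Liberman and Teicher \cite{lt} used the same subgroups
to show that Hurwitz equivalence is undecidable. When the curves do not
match, a covering space shows that the relevant homology class is not
represented by any map of a sphere.

This obstruction disappears once the fundamental group is killed. In
high dimensions, Seidel kills the fundamental group with subcritical
handles, which Floer theory does not see. In dimension four, $2$--handles
are critical, but handles attached along \textit{stabilized} knots are
still invisible to modules over the DGA. A Lagrangian sphere may run
over these handles, and so cannot itself be lifted to a cover. Its
module, however, is a module over the DGA of the original surface.

The key step is to show that this module lifts as a sphere would. The
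argument imports the transfer sequence of a double cover into Legendrian
contact homology, and then climbs a tower of double covers in the manner
of Shapiro and Whitehead's proof of Dehn's lemma \cite{sw}. The
principle that rigid objects can be made equivariant appears, for circle
actions, in Seidel's work on Milnor fibers \cite{seidel-eq}.

Section~\ref{sec:background} collects the facts about handles, the DGA
and its modules that will be needed. Section~\ref{sec:cover} defines the
covering algebra and proves the lifting theorem.
Section~\ref{sec:proof} builds the surfaces $X_v$ and proves the first
two parts of Theorem~\ref{thm:main}. Section~\ref{sec:topology} proves
the third.

\section{Background notions} \label{sec:background}

\subsection{Legendrian links and Stein surfaces}

Up to Weinstein homotopy, a connected four-dimensional Weinstein domain
is obtained from the ball by attaching $1$--handles, and then
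$2$--handles along a Legendrian link $\Lambda = \bigcup_\nu \Lambda_\nu$
in a connected sum of copies of $S^1 \times S^2$. Every such domain is
Stein \cite{gompf}. It retracts onto a cell complex with one vertex, an
edge for each $1$--handle, and a $2$--cell for each oriented component
$\Lambda_\nu$. The coefficient of that cell in a cellular $2$--cycle is
the intersection number of the cycle with the cocore $D_\nu$.

Three standard facts will be used; see \cite{ce}.
\begin{enumerate}
\item Liouville homotopic domains have symplectomorphic completions.
\item Given a Liouville homotopy and a smooth family of Legendrian links
  in its boundaries, attaching handles along the links gives another
  Liouville homotopy.
\item A $2$--handle whose attaching circle meets the belt sphere of a
  $1$--handle transversely in one point cancels that $1$--handle, through
  a Weinstein homotopy.
\end{enumerate}

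A component of a link is \textit{stabilized} if it contains a zigzag
inside a Darboux ball that meets the link in no other arc.

\subsection{The Chekanov--Eliashberg DGA}

Let $\kk$ be the algebraic closure of $\zz/2$. All complexes are graded
by $\zz/2$. Write $\alg(\Lambda)$ for the Chekanov--Eliashberg DGA over
$\kk$, with an idempotent $e_\nu$ for each component and with all
homology coefficients set to $1$. For links that pass over $1$--handles,
it was described combinatorially by Ekholm and Ng \cite{en}. Only the
following properties of their description are needed.

\begin{itemize}
\item[(D1)] $\alg(\Lambda)$ is the tensor algebra over
  $\bigoplus \kk e_\nu$ on a countable, well-ordered set of generators,
  and $\df a$ involves only generators that precede $a$.

\item[(D2)] Each generator $a$ is represented by a path from a component
  $c(a)$ to a component $r(a)$. Each word in $\df a$, joined up by arcs
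  in $\Lambda$, is homotopic to $a$ through paths with ends on $\Lambda$.

\item[(D3)] Suppose that $n$ strands pass over a $1$--handle, that the
  $i$th lies on $\Lambda_{\nu_i}$, and that $\epsilon_i \in \zz/2$
  records its direction. Then there are generators $c^0_{ij}$ for $i<j$
  and $c^1_{ij}$ for all $i,j$. They have degree
  $\epsilon_i + \epsilon_j + 1$ and are represented by paths in the belt
  sphere from strand $j$ to strand $i$. As matrices,
  \begin{equation} \label{eqn:internal}
    \df C^0 = C^0 C^0, \qquad
    \df C^1 = \operatorname{diag}(e_{\nu_i}) + C^0 C^1 + C^1 C^0.
  \end{equation}

\item[(D4)] The DGA of a sublink is obtained by setting to zero the
  idempotents of the other components and all generators that touch
  them. If $\Lambda_\nu$ is stabilized, then $e_\nu$ is a boundary.
\end{itemize}

\subsection{Modules}

Let $\alg$ be a DGA that satisfies (D1). A \textit{module} means a left
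differential graded module. The complex $e_\nu M$ is the \textit{stalk}
of $M$ at $\nu$. The two-term bimodule resolution of a tensor algebra
shows that morphisms from $M$ to $N$ in the derived category are computed
by the complex
\begin{equation} \label{eqn:hom}
  \Hom(M,N) = \prod_\nu \Hom_\kk(e_\nu M, e_\nu N) \;\oplus\;
  \prod_a \Hom_\kk(e_{c(a)} M, e_{r(a)} N).
\end{equation}
An element $f$ has components $f_\nu$ of degree $|f|$ and $f_a$ of degree
$|f|+|a|+1$. Its differential is
\begin{align*}
  (\delta f)_\nu &= d f_\nu + f_\nu d, \\
  (\delta f)_a &= d f_a + f_a d + a f_{c(a)} + f_{r(a)} a + f(\df a),
\end{align*}
where $f$ is extended to words as a derivation. Write $\Ext(M,N)$ for the
homology of this complex. The class of $f$ acts on the homology of the
stalks by the maps $f_\nu$.

Two more facts about the derived category will be used. Idempotents
split in it \cite{bn}. Also, every module is isomorphic in it to a
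\textit{minimal} module, one with $d=0$. This is the usual transfer of
the module structure to homology, carried out by induction on the
generators.

\begin{defn}
A module $M$ is \textit{rigid} if $H(M)$ and $\Ext(M,M)$ are
finite-dimensional and $\Ext^{\mathrm{odd}}(M,M) = 0$.
\end{defn}

The only input from the theory of holomorphic curves, apart from the DGA
itself, is the following.

\begin{thm}[Chantraine, Dimitroglou Rizell and Ghiggini \cite{cdg}]
\label{thm:module}
Let $X$ be the Weinstein domain presented by $\Lambda$, and let $L$ be a
closed, oriented, exact Lagrangian in $X$. There is an
$\alg(\Lambda)$--module $M_L$ with finite-dimensional homology such that
\[
  \chi(e_\nu M_L) = L \cdot D_\nu
  \qquad\text{and}\qquad
  \Ext(M_L, M_L) \cong H^*(L;\kk)
\]
as $\zz/2$--graded vector spaces.
\end{thm}

This also follows by combining the surgery isomorphism \cite{bee,el} with
the theorem that cocores generate the wrapped Fukaya category
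\cite{cdgg,gps}. A Lagrangian sphere in the completion is automatically
exact, and the backward Liouville flow carries it into $X$. Its module is
rigid.

\section{The covering algebra} \label{sec:cover}

Throughout this section, $X^0$ is a connected Weinstein domain presented
by a link $\Lambda^0$, and $\widetilde X \to X^0$ is a connected regular
cover with deck group $\Pi$. For a normal subgroup $B$ of finite index in
$\Pi$, let $X_B = \widetilde X / B$.

\subsection{Generators and differential}

Each component of $\Lambda^0$ bounds the core of its handle, so its
preimage in $X_B$ is a union of homeomorphic copies.

\begin{defn}
The \textit{covering algebra} $\alg_B$ has an idempotent for each lift to
$X_B$ of a component of $\Lambda^0$, and a generator for each lift of a
generator of $\alg(\Lambda^0)$. The differential of a lift $\tilde a$ of
$a$ is obtained by lifting each word of $\df a$, starting from the
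initial component of $\tilde a$.
\end{defn}

By (D2), each lifted word ends on the same component as $\tilde a$.
Hence $\alg_B$ is a DGA, and it satisfies (D1). Note that
$\alg_\Pi = \alg(\Lambda^0)$.

The idempotents of $\alg_B$ correspond to the $2$--cells of $X_B$. An
$\alg_B$--module $N$ with finite-dimensional homology therefore
determines a cellular chain
\[
  z(N) = \sum_\sigma \chi(e_\sigma N)\, \sigma,
\]
which involves at most $\dim H(N)$ cells.

\begin{lem} \label{lem:cycle}
The chain $z(N)$ is a cycle in $X_B$.
\end{lem}

\begin{proof}
Assume that $N$ is minimal. Fix a lift of a $1$--handle, and let the
$i$th strand over it belong to the cell $\sigma_i$. Let $W$ be the direct
sum of the spaces $e_{\sigma_i} N$, with the degree of the $i$th summand
shifted by $\epsilon_i$. The lifts of $C^0$ and $C^1$ that lie in the
chosen handle act on $W$ as odd operators. By \eqref{eqn:internal}, the
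first is a differential and the second is a contraction for it. Thus
\[
  0 = \chi(W) = \sum_i (-1)^{\epsilon_i} \chi(e_{\sigma_i} N).
\]
Up to sign, the right side is the coefficient of the chosen edge in the
boundary of $z(N)$.
\end{proof}

\subsection{Lifting rigid modules}

Pulling a module back to a double cover doubles its dimension. For a
rigid module, half of the pullback suffices.

\begin{prop} \label{prop:halve}
Let $B' \subset B$ be normal subgroups of finite index in $\Pi$ with
$[B:B']=2$, and let $M$ be a rigid $\alg_B$--module. Then there is a
rigid $\alg_{B'}$--module $N$ such that $\dim H(N) = \dim H(M)$ and such
that $z(N)$ projects to $z(M)$.
\end{prop}

\begin{proof}
The deck involution $\iota$ of $X_{B'} \to X_B$ acts freely on the
idempotents and on the generators of $\alg_{B'}$. The orbits are the
idempotents and generators of $\alg_B$. Let $M'$ be the pullback of $M$:
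its stalk at each lift of $\sigma$ is a copy of $e_\sigma M$, and each
lift of $a$ acts as $a$ does.

The involution acts on the complex $\Hom(M',M')$ by freely permuting the
factors in \eqref{eqn:hom}, and the invariant subcomplex is $\Hom(M,M)$.
Since $\kk$ has characteristic two, there is an exact \textit{transfer
sequence}
\[
  0 \longrightarrow \Hom(M,M) \longrightarrow \Hom(M',M')
  \xrightarrow{\;1+\iota\;} \Hom(M,M) \longrightarrow 0.
\]
As $\Ext^{\mathrm{odd}}(M,M) = 0$, the long exact sequence has two
consequences. First, $M'$ is rigid. Second, some even class
$f \in \Ext(M',M')$ maps to the identity of $M$. If $\sigma'$ and
$\sigma''$ are the two lifts of a cell $\sigma$, this means that
\begin{equation} \label{eqn:shift}
  f_{\sigma''} = f_{\sigma'} + 1 \qquad \text{on } H(e_\sigma M).
\end{equation}

Choose a set $\Theta \subset \kk$ that contains exactly one element of
each pair $\{\theta, \theta+1\}$. The algebra
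$\Ext^{\mathrm{even}}(M',M')$ is finite-dimensional, so the spectral
idempotent of $f$ for the eigenvalues in $\Theta$ is a polynomial in $f$.
Let $N$ be the corresponding summand of $M'$. It is rigid, since
$\Ext(N,N)$ is a summand of $\Ext(M',M')$.

The space $H(e_{\sigma'} N)$ is the sum of the generalized eigenspaces of
$f_{\sigma'}$ with eigenvalues in $\Theta$. By \eqref{eqn:shift},
$H(e_{\sigma''} N)$ is the sum of the remaining generalized eigenspaces
of the same operator. Hence
\[
  H(e_{\sigma'} N) \oplus H(e_{\sigma''} N) \cong H(e_\sigma M)
\]
as graded vector spaces, which gives both assertions.
\end{proof}

\subsection{Spheres and stabilized handles}

Recall that a group is \textit{residually $2$} if its homomorphisms to
finite $2$--groups separate its elements. Free groups and their direct
products have this property.

\begin{thm} \label{thm:lift}
Suppose that $\Pi$ is residually $2$. Let $X$ be obtained from $X^0$ by
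attaching handles along a Legendrian link, all of whose components are
stabilized. Then the class of any Lagrangian sphere $S$ in $X$ lies in
the image of the composition
\[
  H_2(\widetilde X) \longrightarrow H_2(X^0) \longrightarrow H_2(X).
\]
\end{thm}

\begin{proof}
Push the new link off the $2$--handles of $X^0$. Then $X$ is presented by
a link $\Lambda^0 \cup \Lambda^s$ in which each component of $\Lambda^s$
is stabilized. Let $M$ be a minimal model of the module $M_S$ from
Theorem~\ref{thm:module}.

If $\nu$ is a component of $\Lambda^s$, then $e_\nu$ is a boundary by
(D4), so $e_\nu M = 0$. It follows from (D4) again that $M$ is a module
over $\alg(\Lambda^0)$, and that the complex $\Hom(M,M)$ is the same over
either DGA. Thus $M$ is a rigid $\alg(\Lambda^0)$--module, and $z(M)$ is
a cycle in $X^0$ that represents $[S]$ in $X$. Let $n = \dim M$.

The group $\Pi$ is countable and residually $2$, and finite $2$--groups
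have central series with factors of order two. So there are normal
subgroups
\[
  \Pi = B_0 \supset B_1 \supset B_2 \supset \cdots
\]
with trivial intersection, each of index two in the one before.
(If $\Pi$ is finite, the chain stops at the trivial group.) By
Proposition~\ref{prop:halve} and Lemma~\ref{lem:cycle}, each cover
$X_{B_j}$ contains a cycle $z_j$ that projects to $z(M)$ and involves at
most $n$ cells.

Let $R$ bound the number of edges in the boundary of a $2$--cell of
$X^0$. A connected component of the support of $z_j$ has at most $nR$
edges, so its fundamental group is generated by edge loops of length at
most $2nR+1$. The images of these loops in $\Pi$ lie in $B_j$. They also
lie in a finite subset of $\Pi$ that does not depend on $j$. For large
$j$, they are therefore trivial. Each component of the support of $z_j$
then lifts to $\widetilde X$, so $z_j$ is the image of a cycle in
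$\widetilde X$.
\end{proof}

\begin{exa}
It matters that each zigzag avoids the rest of the link. Take a
stabilized knot in $S^3$ together with its Reeb push-off. The annulus
between the two components and the two cores form a Lagrangian sphere,
although $H_2(B^4) = 0$. Here the zigzag of each component is entangled
with the other component.
\end{exa}

\section{The proof of undecidability} \label{sec:proof}

\subsection{Structure of the surfaces} \label{ssec:structure}

\subsubsection{The group}

Let $G$ be the free product of $G_0$ with two infinite cyclic groups,
generated by $s$ and $t$. Write
$G = \langle x_1, \ldots, x_k \mid r_1, \ldots, r_l \rangle$, where the
generators are those of $G_0$ together with $s$ and $t$. Let $F$ be the
free group on $x_1, \ldots, x_k$. Mihailova's subgroup
$H \subset F \times F$ is generated by the $m = k+l$ elements
$(x_i, x_i)$ and $(r_j, 1)$; call these $h_1, \ldots, h_m$.

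To a word $v$ in the generators of $G_0$, associate the elements
\[
  w = v s v^{-1} s^{-1} \qquad\text{and}\qquad u = t w t^{-1} w^{-1}
\]
of $F$.

\begin{lem} \label{lem:group}
\begin{enumerate}
\item If $v = 1$ in $G_0$, then $(u,1) \in H$.
\item If $v \neq 1$ in $G_0$, then there is a homomorphism
  $\pi \colon F \to \widehat G$ such that $\pi(u)$ is central of infinite
  order, and $\pi(x) = \pi(y)$ for all $(x,y) \in H$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v = 1$ in $G_0$, then $u$ is a product of conjugates of the
$r_j^{\pm 1}$. Conjugating the elements $(r_j,1)$ by the diagonal, which
lies in $H$, gives $(u,1) \in H$.

If $v \neq 1$, then $w$ has infinite order in $G_0 * \langle s \rangle$.
Let $\langle \zeta \rangle$ be infinite cyclic. Then $w$ and $\zeta$
generate a copy of $\zz^2$ in
$(G_0 * \langle s \rangle) \times \langle \zeta \rangle$. Let
$\widehat G$ be the HNN extension with stable letter $t$ and relations
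$t w t^{-1} = \zeta w$ and $t \zeta t^{-1} = \zeta$. The element $\zeta$
is central and has infinite order in $\widehat G$. The natural map
$\pi \colon F \to \widehat G$ sends $u$ to $\zeta$. It factors through
$G$, so $\pi(x) = \pi(y)$ on $H$.
\end{proof}

\subsubsection{The fiber}

Let $P'$ be a disk with $2k$ holes, divided into two groups of $k$.
Remove the interiors of two more disks $p$ and $q$ to obtain a planar
surface $P$. Choose disjoint compact subsurfaces $P_1$ and $P_2$ in the
interior of $P$, each a disk with $k+1$ holes. The first surrounds $p$
and the first group, and the second surrounds $q$ and the second group.
Join $p$ to $q$ by an embedded arc $\alpha = \alpha_1 \alpha_2$, where
$\alpha_1$ and $\alpha_2$ meet at a base point outside $P_1 \cup P_2$.

Choose simple closed curves $\gamma_1, \ldots, \gamma_k$ in $P_1$ so that
$\gamma_i$ encloses exactly $p$ and the $i$th hole of the first group,
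and meets $\alpha$ once. Choose $\gamma'_1, \ldots, \gamma'_k$ in $P_2$
in the same way. When joined to the base point along $\alpha$, these
curves give loops $x_1, \ldots, x_k$ and $\bar x_1, \ldots, \bar x_k$.
Make the standard choice, for which the loops form a free basis of
\[
  Q = \pi_1(P') = F * \bar F.
\]
For $y \in F$, write $\bar y$ for its copy in the second factor.

Let $c \subset P$ be the boundary of a regular neighborhood of
$p \cup \alpha \cup q$ in $P'$. A neighborhood of $c$ is a $0$--handle
together with a $1$--handle, and this extends to a handle decomposition
of $P$. Thus $P$ has a Weinstein structure $\lambda_P$ with one minimum
whose skeleton contains $c$. In particular, $\lambda_P|_c = 0$. Fix a
thin collar $N$ of $\df P$ that misses $P_1 \cup P_2 \cup c$.

The Dehn twist along $\gamma_i$ can be realized by a symplectomorphism
$\tau$ that is supported in the interior of $P_1$ and is \textit{exact}
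there:
\[
  \tau^* \lambda_P = \lambda_P + df,
  \qquad f \text{ supported in the interior of } P_1.
\]
Indeed, for any area-preserving twist, $\tau^*\lambda_P - \lambda_P$ is a
closed form with compact support in the interior of $P_1$. Its compactly
supported cohomology class can be cancelled by composing with a
symplectic flow supported there. Do the same for $\gamma'_i$ in $P_2$.
Since $F$ is free and the supports are disjoint, these twists define an
action of $F \times F$ on $P$ by exact symplectomorphisms. The generators
$(x_i,1)$ and $(1,x_i)$ act by the twists along $\gamma_i$ and
$\gamma'_i$, respectively.

Each twisting curve is parallel to the boundary in $P'$. So the twists
extend to diffeomorphisms of $P'$ that are isotopic to the identity, if
the boundary is allowed to move, and that act trivially on $Q$. They do
not act trivially on arcs from $p$ to $q$. Such an arc is homotopic in
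$P'$ to $\alpha_1 g \alpha_2$ for a unique $g \in Q$, called its
\textit{class}. The twist along $\gamma_i$ inserts one copy of
$x_i^{\pm 1}$ after $\alpha_1$, and the twist along $\gamma'_i$ inserts
one copy of $\bar x_i^{\pm 1}$ before $\alpha_2$. After orienting the
loops suitably,
\begin{equation} \label{eqn:class}
  (x,y) \in F \times F \text{ takes an arc of class } g
  \text{ to an arc of class } x \, g \, \bar y^{-1}.
\end{equation}

\subsubsection{The bundle}

Let $\Sigma$ be a disk with $m+1$ holes. Denote its inner boundary
circles by $\df_0, \ldots, \df_m$ and its outer boundary by $\df_\infty$.
Give $\Sigma$ a Weinstein structure $\lambda_\Sigma$ with one minimum and
$m+1$ saddles, such that the ascending manifold of the $i$th saddle is an
arc $\beta_i$ from $\df_i$ to $\df_\infty$.

For $i \geq 1$, choose a thin strip $T_i$ that runs parallel to $\beta_i$
and misses the critical points and all of the $\beta_j$. Cut
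$P \times \Sigma$ along one side of each strip and reglue by $h_i$. The
result is a flat bundle $E \to \Sigma$ with monodromy group $H$. Its
monodromy around $\df_0$ is trivial.

Write $h_i^* \lambda_P = \lambda_P + df_i$. Let $\rho_i$ be a function on
$T_i$ that equals $1$ near the reglued side and $0$ near the other side.
For a constant $\kappa > 0$, define a $1$--form on $E$ by
\[
  \lambda =
  \begin{cases}
    \lambda_P + d(\rho_i f_i) + \kappa \lambda_\Sigma
      & \text{over } T_i, \\
    \lambda_P + \kappa \lambda_\Sigma & \text{elsewhere.}
  \end{cases}
\]
This is Thurston's construction; compare \cite{lvw}.

More generally, call a form on $E$ \textit{admissible} if in flat
trivializations it equals $\lambda_P + df + \kappa \eta$. Here $\eta$ is
a Liouville form on $\Sigma$ that agrees with $\lambda_\Sigma$ near the
boundary, and $f$ is a locally defined function that vanishes when the
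fiber coordinate is outside $P_1 \cup P_2$. Convex combinations of
admissible forms are admissible.

The derivative of an admissible form is the symplectic form
$d\lambda_P + \kappa \, d\eta$. Its Liouville field is the product field
wherever $f = 0$, and its component along the base is the Liouville field
of $\eta$ up to an error of order $1/\kappa$. Hence, for any compact
family of pairs $(f,\eta)$ and all large $\kappa$, the Liouville fields
point out of both faces of $E$. Round the corners once and for all,
transversely to the product field. Fix $\kappa$ large enough for the next
lemma and for the $2m$ families in the proof of Lemma~\ref{lem:move}.
None of these conditions depends on $v$.

\begin{lem} \label{lem:weinstein}
For large $\kappa$, the domain $(E,\lambda)$ is Weinstein. Its critical
points are the products of those of $P$ and those of $\Sigma$.
\end{lem}

\begin{proof}
Let $\phi_P$ and $\phi_\Sigma$ be Lyapunov functions on $P$ and $\Sigma$.
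Let $\psi$ be any function on $E$ that equals $\phi_P$ over small
neighborhoods of the critical points of $\Sigma$. Over these
neighborhoods the structure is a product, so $C\phi_\Sigma + \psi$ is a
Lyapunov function there for every $C>0$. Elsewhere, the derivative of
$\phi_\Sigma$ along the Liouville field has a positive lower bound once
$\kappa$ is large. So $C\phi_\Sigma + \psi$ is a Lyapunov function on all
of $E$ for large $C$. As the Liouville field points outward, this
function can be modified near $\df E$ to be constant on it.
\end{proof}

\subsubsection{The handles}

Three kinds of Legendrians in $\df E$ will be used. All lie over
$\df\Sigma$ and away from the corners.

The first is the knot $J = c \times \{b_\infty\}$, where $b_\infty$ is
the outer end of $\beta_0$.

The second is a link $\Lambda^s$ that will kill the fundamental group.
Choose a short arc $I \subset \df_\infty$ that misses the $\beta_i$ and
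whose backward Liouville flow misses the strips. Choose a small disk
$U \subset N$ that misses the ascending arcs of the saddles of $P$. The
link $\Lambda^s$ consists of:
\begin{itemize}
\item[(a)] for each saddle of $P$, a knot in $P \times I$ whose
  projection to $P$ crosses the ascending arc of that saddle once and
  misses the other ascending arcs;
\item[(b)] for each $i = 0, \ldots, m$, a knot in $U \times \df_i$ that
  crosses the fiber over the inner end of $\beta_i$ once; and
\item[(c)] a small unknot in $P \times I$ with Thurston--Bennequin number
  $-2$, whose projection misses the ascending arcs.
\end{itemize}
All crossings here are transverse. By Legendrian approximation and the
addition of small zigzags, the components can be taken to be disjoint,
Legendrian and stabilized.

The third lies in $P \times \df_0$, where the contact form is
$\lambda_P + d\theta$ for a circular coordinate $\theta$. Let
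$\gamma \subset P \setminus N$ be an \textit{exact curve}, that is, a
simple closed curve on which $\lambda_P$ has a primitive. The graph of
minus this primitive is a Legendrian knot $K(\gamma)$. It is disjoint
from $J \cup \Lambda^s$ and is unique up to rotation in $\theta$.

\begin{defn}
Let $X'$ be the result of attaching handles to $E$ along
$J \cup \Lambda^s$. Let $X(\gamma)$ be the result of attaching one more
handle along $K(\gamma)$. For a word $v$, set
\[
  c_v = (u,1) \cdot c \qquad\text{and}\qquad X_v = X(c_v).
\]
\end{defn}

The curve $c_v$ is exact because $F \times F$ acts by exact
symplectomorphisms. For the empty word, $u = 1$ and $X_1 = X(c)$.

\begin{lem} \label{lem:diagram}
The domain $X'$ is Weinstein homotopic to $X_{\Lambda_*}$ for some
Legendrian link $\Lambda_* \subset \rr^3$. There is an algorithm that
produces from $v$ a front for a knot $K_v$ such that $X_v$ is Weinstein
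homotopic to $X_{\Lambda_* \cup K_v}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:weinstein}, $E$ has one $0$--handle, a $1$--handle for
each saddle of $P$, and a $1$--handle for each saddle of $\Sigma$. The
Liouville field is the product field over the backward flow of $I$ and
near each $\beta_i$.

It follows that a knot of type (a) meets the belt sphere for its own
saddle of $P$ once and meets no other belt sphere. Likewise, the $i$th
knot of type (b) meets the belt sphere for the $i$th saddle of $\Sigma$
once and misses those for the other saddles of $\Sigma$. Cancel the
handles of type (a) against the $1$--handles from $P$. Since the knots of
type (a) miss the remaining belt spheres, this does not change the
intersections of those spheres with the knots of type (b). Then cancel
the handles of type (b). No $1$--handles remain, which proves the first
assertion.

Let $\Gamma \subset P \times \df_0$ be the copy of the skeleton of $P$ at
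$\theta = 0$. It is a Legendrian graph in $\df X'$. Push it off the
$2$--handles of $X_{\Lambda_*}$ by a contact isotopy. This gives a
contact embedding of a neighborhood of $\Gamma$ into
$\rr^3 \setminus \Lambda_*$.

The backward Liouville flow of $P$ moves $c_v$ through exact curves in
$P \setminus N$. It carries $c_v$ toward the skeleton and shrinks its
primitive exponentially. So it induces a Legendrian isotopy of $K(c_v)$
in $\df X'$ that ends in the chosen neighborhood of $\Gamma$. Let $K_v$
be the image of the resulting knot under the embedding.

This recipe uses only finitely many fixed objects: the form $\lambda_P$,
the curve $c$, the $2k$ twists, the embedding, and $\Lambda_*$. All may
be taken to be computable. (For the embedding, approximate it by a
polynomial map and correct the result by Gray's theorem.) Hence $K_v$ can
be computed from $v$ to any precision, and a generic front for it can be
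drawn.
\end{proof}

\subsection{Moving a hole}

The hole bounded by $\df_0$ has trivial monodromy, so it can be moved
around the other holes without changing the bundle. Only the curve
$\gamma$ is affected.

\begin{lem} \label{lem:move}
For every exact curve $\gamma \subset P \setminus N$ and every $h \in H$,
the pairs $(X', K(\gamma))$ and $(X', K(h \cdot \gamma))$ are related by
diffeomorphisms and by Liouville homotopies that carry the knot through
Legendrians. In particular, $X(\gamma)$ and $X(h \cdot \gamma)$ are
symplectomorphic.
\end{lem}

\begin{proof}
It suffices to treat $h = h_i^{\pm 1}$. Fill in $\df_0$ with a disk $D$,
and extend the flat bundle over it. Choose a loop based in $D$ that
crosses $T_i$ once and misses the other strips, oriented so that its
holonomy is $h$. Choose an isotopy of $\Sigma \cup D$ that is supported
in the interior, drags $D$ once around this loop, and ends at a map that
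is the identity near $D$.

Parallel transport along the tracks of this isotopy defines a
diffeomorphism $\Phi$ of $E$ that preserves the flat structure. It is the
identity over a neighborhood of each of
$\df_1, \ldots, \df_m, \df_\infty$. Over a neighborhood of $\df_0$, it is
$h \times \mathrm{id}$. Since $h$ is supported in $P_1 \cup P_2$, the map
$\Phi$ is the identity near the corners and near $J \cup \Lambda^s$.

The form $\Phi^*\lambda$ is admissible. Hence the forms
\[
  \lambda_r = (1-r)\lambda + r \, \Phi^* \lambda, \qquad 0 \le r \le 1,
\]
give a Liouville homotopy of $E$. This homotopy is constant near
$J \cup \Lambda^s$, so it extends to $X'$, as does $\Phi$.

Write $h^*\lambda_P = \lambda_P + df$. On $P \times \df_0$, the form
$\lambda_r$ restricts to $\lambda_P + r\,df + d\theta$. The curve
$\gamma$ is exact for each of these forms, and its Legendrian lifts $K_r$
vary smoothly and miss $\Lambda^s$. Now $K_0 = K(\gamma)$. At the other
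end, $\Phi$ takes $\lambda_1$ to $\lambda$, and it takes $K_1$ to a
Legendrian lift of $h \cdot \gamma$.
\end{proof}

\begin{lem} \label{lem:sphere}
The knot $K(c)$ bounds a Lagrangian disk in $X'$, and $X(c)$ contains a
Lagrangian sphere.
\end{lem}

\begin{proof}
The arc $\beta_0$ misses the strips. Both $\lambda_P|_c$ and
$\lambda_\Sigma|_{\beta_0}$ vanish, so $c \times \beta_0$ is an embedded
Lagrangian annulus in $E$ that is tangent to the Liouville field. Its
boundary is $J \cup K(c)$. Adding the core of the handle along $J$ gives
the disk. Adding the core of the handle along $K(c)$ then gives the
sphere.
\end{proof}

\subsection{Proof of the main theorem}

It remains to obstruct spheres when $v \neq 1$. Let $X^0$ be obtained
from $E$ by attaching handles along $J$ and $K(c_v)$ only. Thus $X_v$ is
obtained from $X^0$ by attaching handles along the stabilized link
$\Lambda^s$.

Filling in $p$ and $q$ in every fiber embeds $E$ in a $P'$--bundle over
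$\Sigma$. The monodromies of this bundle are isotopic to the identity, so
it is trivial:
\begin{equation} \label{eqn:embed}
  E \subset P' \times \Sigma.
\end{equation}
The curves $c$ and $c_v$ bound disks in $P'$. Therefore
\eqref{eqn:embed} induces a surjection
\[
  \pi_1(X^0) \longrightarrow \Pi = Q \times \pi_1(\Sigma).
\]
Let $\widetilde X \to X^0$ be the corresponding cover. The group $\Pi$ is
a product of free groups, so it is residually $2$.

\begin{prop} \label{prop:obstruction}
If $v \neq 1$ in $G_0$, then every class in the image of
$H_2(\widetilde X) \to H_2(X^0)$ has self-intersection number zero.
\end{prop}

\begin{proof}
The first step is to describe the preimage $\widetilde E$ of $E$. Let
$\widetilde \Sigma$ be the universal cover of $\Sigma$, and let
$\widetilde P$ be the preimage of $P$ in the universal cover of $P'$.
Using the flat structure to trivialize the pullback of $E$ to
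$\widetilde \Sigma$ identifies $\widetilde E$ with
$\widetilde P \times \widetilde \Sigma$.

The surface $\widetilde P$ is a contractible surface with the lifts of
$p$ and $q$ removed. So $H_1(\widetilde E)$ is freely generated by the
boundaries of these lifts. Label them $p_g$ and $q_g$ for $g \in Q$, in
such a way that a lift of an arc of class $g'$ that starts at $p_g$ ends
at $q_{gg'}$.

In this trivialization, each lift of the handle along $J$ is attached
along a lift of a curve $h \cdot c$ with $h \in H$. Each lift of the
handle along $K(c_v)$ is attached along a lift of a curve $h \cdot c_v$
with $h \in H$. Write $h = (x,y)$. Each of these curves bounds a
neighborhood in $P'$ of $p$, $q$ and an arc joining them. By
\eqref{eqn:class}, the class of the arc is $x \bar y^{-1}$ in the first
case and $x u \bar y^{-1}$ in the second. Hence the attaching circles
have homology classes of the form
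\begin{equation} \label{eqn:attach}
  p_g + q_{g x \bar y^{-1}}
  \qquad\text{and}\qquad
  p_g + q_{g x u \bar y^{-1}},
\end{equation}
respectively.

Take $\pi \colon F \to \widehat G$ from Lemma~\ref{lem:group}, and put
$\zeta = \pi(u)$. Extend $\pi$ to $Q$ by $\pi(\bar y) = \pi(y)$. Since
$\pi(x) = \pi(y)$ and $\zeta$ is central,
\[
  \pi(x \bar y^{-1}) = 1 \qquad\text{and}\qquad
  \pi(x u \bar y^{-1}) = \zeta.
\]
As $\zeta$ has infinite order, there is a function
$n \colon \widehat G \to \zz$ with $n(g\zeta) = n(g)+1$ for all $g$.
Define homomorphisms
$\mu_0, \mu_1 \colon H_1(\widetilde E) \to \zz$ by
\[
  \mu_0(p_g) = 1, \quad \mu_0(q_g) = 0, \qquad
  \mu_1(p_g) = -n(\pi(g)), \quad \mu_1(q_g) = n(\pi(g)).
\]
On the two types of class in \eqref{eqn:attach}, $\mu_0$ takes the values
$1$ and $1$, while $\mu_1$ takes the values $0$ and $1$.

Now consider a class in $H_2(\widetilde X)$. Its image in
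$H_2(\widetilde X, \widetilde E)$ is a finite combination of lifted
handles whose boundary vanishes in $H_1(\widetilde E)$. Let $a$ be the
sum of the coefficients of the lifts of $J$, and let $b$ be the sum for
$K(c_v)$. Applying $\mu_0$ and $\mu_1$ to the boundary gives $a+b = 0$
and $b = 0$. So the projected class vanishes in $H_2(X^0, E)$, and
therefore comes from $H_2(E)$. Finally, $P'$ and $\Sigma$ are planar, so
\eqref{eqn:embed} embeds $E$ in $\rr^4$. The intersection form of $E$ is
thus zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (2)]
Lemma~\ref{lem:diagram} supplies $\Lambda_*$ and the algorithm.

If $v = 1$ in $G_0$, then $(u,1) \in H$ by Lemma~\ref{lem:group}. So
$X_v$ is symplectomorphic to $X_1$ by Lemma~\ref{lem:move}, and it
contains a Lagrangian sphere by Lemma~\ref{lem:sphere}.

Suppose that $v \neq 1$ and that $S$ is a Lagrangian sphere in $X_v$. By
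Theorem~\ref{thm:lift}, the class $[S]$ comes from $H_2(\widetilde X)$.
By Proposition~\ref{prop:obstruction}, $[S]^2 = 0$. But the normal bundle
of $S$ is $T^*S^2$, so $[S]^2 = -2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $G_0$ have unsolvable word problem. For the links
$\Lambda_* \cup K_v$, each of the first two questions has a positive
answer exactly when $v = 1$ in $G_0$.

For the third, consider $K_v$ as a knot in the boundary of
$X' = X_{\Lambda_*}$. If $v = 1$, then $K_v$ bounds a Lagrangian disk by
Lemmas~\ref{lem:move} and \ref{lem:sphere}, since this property is
preserved by Liouville homotopy and Legendrian isotopy. Conversely, a
Lagrangian disk bounded by $K_v$ and the core of the last handle form a
Lagrangian sphere in $X_v$, which forces $v = 1$.
\end{proof}

\section{Undecidability and the topology of the surfaces}
\label{sec:topology}

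Neither the contact boundary nor the homeomorphism type sees the word
$v$. Both facts come from an action of $F \times F$ on $\df X'$.

\subsection{The contact boundary}

For $g \in F \times F$, write $g^*\lambda_P = \lambda_P + df_g$, with
$f_g$ supported in $P_1 \cup P_2$. The map
\[
  \varphi_g(b, \theta) = \bigl(g(b), \, \theta - f_g(b)\bigr)
\]
of $P \times \df_0$ preserves the contact form $\lambda_P + d\theta$. It
is supported away from the corners and from $J \cup \Lambda^s$, so it
extends by the identity to a contactomorphism of $\df X'$. The assignment
$g \mapsto \varphi_g$ is a homomorphism, and $\varphi_g$ takes
$K(\gamma)$ to a Legendrian lift of $g \cdot \gamma$. Taking $g = (u,1)$
and performing Legendrian surgery proves:

\begin{prop} \label{prop:boundary}
The boundaries of $X_v$ and $X_1$ are contactomorphic.
\end{prop}

\subsection{The homeomorphism type}

The following consequence of Boyer's extension of Freedman's
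classification will be used \cite[Theorem 0.7 and Proposition
0.8]{boyer}. Let $V$ be a compact, simply connected four-manifold with
connected boundary and odd intersection form. Then any
orientation-preserving homeomorphism of $\df V$ that acts trivially on
$H_1(\df V)$ and $H_2(\df V)$ extends to a homeomorphism of $V$.

\begin{prop} \label{prop:homeo}
The manifolds $X_v$ and $X_1$ are homeomorphic.
\end{prop}

\begin{proof}
The manifold $X'$ is simply connected by Lemma~\ref{lem:diagram}. Its
intersection form is odd, since the unknot of type (c) gives a sphere of
square $-3$.

The map $\varphi_{(x_i,1)}$ is smoothly isotopic to the twist along the
torus $\gamma_i \times \df_0$ in the direction of $\gamma_i$. It
therefore acts on $H_1(\df X')$ by
\[
  y \longmapsto y \pm \bigl(y \cdot [\gamma_i \times \df_0]\bigr)\,[\gamma_i].
\]
Since $P$ is planar, $[\gamma_j] \cdot [\gamma_i \times \df_0] = 0$ for
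all $i$ and $j$, so these automorphisms commute. As $u$ is a commutator,
$\varphi_{(u,1)}$ acts trivially on $H_1(\df X')$. By Poincar\'e duality,
it acts trivially on $H_2(\df X')$ as well.

Thus $\varphi_{(u,1)}$ extends to a homeomorphism of $X'$. It takes the
framed knot $K(c)$ to the framed knot $K(c_v)$, so it extends further to
a homeomorphism from $X_1$ to $X_v$.
\end{proof}

Propositions~\ref{prop:boundary} and \ref{prop:homeo} complete the proof
of Theorem~\ref{thm:main}.

\begin{rem}
The argument does not determine whether $X_v$ is diffeomorphic to $X_1$
when $v \neq 1$. If Theorem~\ref{thm:lift} were true for smoothly
embedded spheres of square $-2$, then the same family would show that the
diffeomorphism problem for compact, simply connected four-manifolds is
undecidable. That statement is not proved here.
\end{rem}

\end{document}
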